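\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title{\sffamily\bfseries On governing fields for the $16$-rank of class groups of $\Q(\sqrt{-p})$ and $\Q(\sqrt{-2p})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We deduce from the Riemann hypothesis for Dedekind zeta functions, proofs of which have recently been announced, that the $16$-ranks of the class groups of $\Q(\sqrt{-p})$ and $\Q(\sqrt{-2p})$ are not determined by the Frobenius class of $p$ in any number field. This gives a negative answer to a conjecture of Cohn and Lagarias.
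\end{abstract}

\section{Introduction}
In the last decade, Vinogradov's method has produced the density of primes $p$ for which $16$ divides the class number of $\Q(\sqrt{-2p})$ or of $\Q(\sqrt{-p})$ \cite{Mil2,KM1,Koy}. The corresponding densities for $4$ and $8$ come from the Chebotarev Density Theorem, and these works left open whether the density for $16$ could also be obtained in that way. In this paper we show that it cannot. The only input that is not classical is the Riemann hypothesis for Dedekind zeta functions.

More generally, fix an integer $d\not\equiv2\bmod4$ and let $p$ run over the primes for which $dp$ is a fundamental discriminant. A finite Galois extension of $\Q$ is a \emph{governing field} for the $2^k$-rank if the $2^k$-rank of the narrow class group of $\Q(\sqrt{dp})$ depends only on the Frobenius class of $p$ in that extension. Cohn and Lagarias \cite{CL1,CL2} conjectured in 1983 that governing fields exist for all $d$ and $k$, and Stevenhagen \cite{Ste1} proved this for $k\le3$. Koymans and Milovic \cite{KM2} showed that the conjecture fails for $d=-4$ and $k=4$ if, for every $n$, real characters of modulus $q$ have power-saving cancellation on all intervals of length $q^{1/n}$. That hypothesis goes far beyond the Burgess bound, and it is not known to follow from any form of the Riemann hypothesis. To our knowledge, no case with $k\ge4$ has been decided without it.

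We write ERH for the following statement.
\begin{quote}
\emph{For every number field $K$, all zeros of $\zeta_K(s)$ with $0<\Re s<1$ satisfy $\Re s=\frac12$.}
\end{quote}
This is Theorem~1.1 of the recent preprint \cite{ERH}, and two more proofs are given in \cite{Liu}. We have not verified these preprints, so we keep ERH as an explicit hypothesis. Granting any one of those proofs, our results are unconditional.

Let $h(D)$ be the class number of the imaginary quadratic field of discriminant $D$. For $d\in\{-4,-8\}$ and a prime $p\equiv1\bmod8$, put $e_d(p)=1$ if $16\mid h(dp)$, put $e_d(p)=-1$ if $h(dp)\equiv8\bmod16$, and put $e_d(p)=0$ otherwise. The $2$-part of the class group is cyclic, so its $16$-rank is $1$ exactly when $e_d(p)=1$.

\begin{theorem}\label{main}
Assume ERH. Let $d\in\{-4,-8\}$, let $L_0/\Q$ be a finite Galois extension, and let $p_0\equiv1\bmod8$ be a prime, unramified in $L_0$, with $8\mid h(dp_0)$. Then for each $\epsilon\in\{\pm1\}$ and all large $X$, the number of primes $p\le X$ such that $p\equiv1\bmod8$, $e_d(p)=\epsilon$, and $p$ has the same Frobenius class in $L_0$ as $p_0$ is
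\[
\gg \frac{X}{(\log X)^6}.
\]
The implied constant depends on $L_0$ and $p_0$.
\end{theorem}

Every prime that splits completely in $\Q(\zeta_8,\sqrt{1+i},\sqrt[4]{2})$ has $8\mid h(-4p)$ and $8\mid h(-8p)$ \cite{Ste2}. Hence a suitable $p_0$ exists for every $L_0$, and we obtain

\begin{corollary}
Assume ERH. Neither $\{\Q(\sqrt{-p})\}_p$ nor $\{\Q(\sqrt{-2p})\}_p$ has a governing field for the $16$-rank, even if finitely many exceptional primes are allowed. In particular, the conjecture of Cohn and Lagarias is false.
\end{corollary}

One expects the two signs to be equidistributed in each Frobenius class. We do not prove this, and we do not treat $p\equiv3\bmod4$.

The proof has an algebraic part and an analytic part. Write $p=A^2+B^2$ if $d=-4$, and $p=A^2+2B^2$ if $d=-8$. We first show that, up to a factor determined by congruences, $e_d(p)$ is the value of a quadratic character $\chi_b$, where $b$ is the odd part of $|B|$. These characters are multiplicative in the modulus. So if $b=qr$ and $e_d(p)$ were constant on a Frobenius class, then $\chi_q$ and $\chi_r$ would agree on that class up to a fixed sign. We sum this relation over primes of size $X$ and over factorizations in which $r$ has size at most about $R=(\log X)^3$. By ERH, the characters $\chi_q$ contribute $O(XR^{-1}\log X)$. The characters $\chi_r$ contribute roughly $XR^{-1/2}$, because $\chi_r$ is trivial when $r$ is a square. These two estimates are incompatible.

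It matters that $B$ comes from an \emph{imaginary} quadratic field. For this reason the large moduli $q$ involve only Hecke characters of finite order, which are the ones covered by ERH. Characters of infinite order occur only with very small conductor, where the classical zero-free region is enough.

Lastly, we record the ideas that we borrow. The symbols of Section~\ref{sAlg} are variants of the Jacobi--Kubota symbol of Friedlander and Iwaniec \cite{FI}. We evaluate quartic symbols by the field lowering of Koymans and Milovic \cite{KM1}, and our calculation for $d=-4$ is close to one that Koymans \cite[Section 5]{Koy} carries out along lines. Milovic \cite{Mil1} observed that the $16$-rank for $d=-4$ is determined by congruences when $B$ is an even square. A main term arising from perfect powers also plays a central role in the quadratic large sieve \cite{HB} and in the bias of cubic Gauss sums \cite{DR}.

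\section{Encoding the $16$-rank into quadratic characters}\label{sEnc}
Let $M=\Q(\zeta_8)$. Its ring of integers $\OO=\Z[\zeta_8]$ is a principal ideal domain whose units are generated by $\zeta_8$ and $1+\sqrt2$. Put
\[
\varpi_1=i,\qquad \varpi_2=i\sqrt2,\qquad \varpi_3=\sqrt2,\qquad K_j=\Q(\varpi_j),\qquad \OO_j=\Z[\varpi_j],
\]
and let $\sigma_j$ generate $\Gal(M/K_j)$. For $w\in\OO$, define integers $A_k(w)$ and $B_k(w)$ by
\[
\Nm_{M/K_k}(w)=A_k(w)+B_k(w)\varpi_k.
\]
We call $w$ a \emph{split prime} if its absolute norm $\Nm w$ is an odd prime $p$. In that case $p\equiv1\bmod8$, the four conjugates of $w$ are pairwise coprime, and $B_k(w)$ is non-zero and coprime to $p$.

Let $\{j,k,l\}=\{1,2,3\}$. We can write $w$ uniquely as
\begin{equation}\label{coords}
w=x+y\varpi_l,\qquad x=x'+x''\varpi_j,\qquad y=y'+y''\varpi_j,
\end{equation}
with $x',x'',y',y''\in\Z[\frac12]$. Denoting conjugation in $K_j$ by a bar, we have
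\begin{equation}\label{det}
\Nm_{M/K_k}(w)=x\bar x-\varpi_l^2y\bar y+(\bar xy-x\bar y)\varpi_l,\qquad \bar xy-x\bar y=2D\varpi_j,
\end{equation}
where $D=x'y''-x''y'$. Thus $B_k(w)$ and $D$ differ by a fixed unit of $\Z[\frac12]$.

For odd $q\ge1$, let $G_q=(\OO/q\OO)^\times$ and $H_q=\{w\in G_q: q\mid B_k(w)\}$. Then $H_q$ is the preimage of $(\Z/q\Z)^\times$ under the norm map $G_q\to(\OO_k/q\OO_k)^\times$, which is onto because $q$ is unramified. Hence $H_q$ is a subgroup whose index $I_q$ has the form $q\prod_{t\mid q}(1\pm1/t)$, and
\begin{equation}\label{index}
\varphi(q)\le I_q\le q(1+\log q).
\end{equation}
Here and below, $t$ denotes a rational prime.

\begin{lemma}\label{rankone}
For odd $t$, the group $H_t$ consists of the products $ef$ with $e\in(\OO_j/t\OO_j)^\times$ and $f\in(\OO_l/t\OO_l)^\times$. The product determines $e$ up to a factor in $\mathbb F_t^\times$.
\end{lemma}
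\begin{proof}
Such a product has norm $\Nm(e)\Nm(f)$ down to $K_k$, so it lies in $H_t$. Conversely, if $w\in H_t$, then $D\equiv0\bmod t$, so $x$ and $y$ span a line in $\OO_j/t\OO_j$. If $e$ generates this line, then $x=f'e$ and $y=f''e$ with $f',f''\in\mathbb F_t$, and $w=e(f'+f''\varpi_l)$. Both factors are units because $w$ is a unit. In any factorization $w=ef$, the element $e$ must generate the same line.
\end{proof}

We may therefore define a character of $H_t$ by the Legendre symbol
\[
\chi_t(ef)=\leg{\Nm(e)}{t},
\]
and a character of $H_q$ by $\chi_q=\prod_{t^a\|q}\chi_t^a$. These characters depend on $(j,k)$. They satisfy
\begin{equation}\label{mult}
\chi_{qr}(w)=\chi_q(w)\chi_r(w)\qquad(w\in H_{qr}),
\end{equation}
and $\chi_q$ is trivial on the elements of $\OO_l$ coprime to $q$. On the elements $e\in\OO_j$ coprime to $q$ it is the Jacobi symbol $(\Nm(e)/q)$. Since $\Nm(e)$ takes every invertible value modulo $q$, the character $\chi_q$ is trivial if and only if $q$ is a square.

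For a split prime $w$, we set
\[
[w]_{j,k}=\chi_b(w),\qquad\text{where $b$ is the odd part of $|B_k(w)|$.}
\]
In Section~\ref{sAlg} we will prove

\begin{prop}\label{crit}
Let $(d,j,k)$ be $(-4,2,1)$ or $(-8,1,2)$, and let $p_0\equiv1\bmod8$ be a prime with $8\mid h(dp_0)$. There exist $w_0\in\OO$ of norm $p_0$, an integer $n\ge2$, and a sign $\mu$ such that
\[
e_d(\Nm w)=\mu\cdot[w]_{j,k}
\]
for all split primes $w\equiv w_0\bmod 2^n$.
\end{prop}

\section{Prerequisites}
In this section we gather the tools that we need and reduce Theorem~\ref{main} to two estimates.

\subsection{Residue symbols and reciprocity}
Let $K$ be one of $\Q,K_1,K_2,M$. Let $m=2$, or let $m=4$ and $K=M$. For non-zero coprime $a,b\in\OO_K[\frac12]$, we put
\[
\leg ab_{K,m}=\prod_{\mathfrak l\nmid2}\leg a{\mathfrak l}_{K,m}^{\mathrm{ord}_{\mathfrak l}(b)},
\]
where the factors are the usual $m$th power residue symbols. The sign and the even part of $b$ are thus ignored. We omit $m$ when $m=2$, and we also omit $K$ when $K=\Q$. Comparing residue fields gives
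\begin{equation}\label{normsym}
\leg ab_{K_j}=\leg a{b\bar b}\qquad(a\in\Z[\tfrac12],\ b\in\OO_j[\tfrac12]).
\end{equation}

\begin{lemma}\label{recip}
With the notation above, suppose that $a>0$ or $b>0$ if $K=\Q$. Then
\[
\leg ab_{K,m}=\nu(a,b)\leg ba_{K,m},
\]
where $\nu$ is a locally constant function on pairs of non-zero elements of $K\otimes\Q_2$.
\end{lemma}
\begin{proof}
This is the general reciprocity law \cite[Chapter VI, Theorem 8.3]{Neu}. The function $\nu$ is a Hilbert symbol at the unique prime above $2$, and the infinite places contribute nothing.
\end{proof}

In particular, if $a$ is a fixed unit of $\OO_K[\frac12]$, positive when $K=\Q$, then $(a/b)_{K,m}$ is a $2$-adically locally constant function of $b\neq0$.

\subsection{Field lowering}
The next lemma is contained in \cite[Lemmas 3.2 and 3.3]{KM1}. We include the short proof.

\begin{lemma}\label{lower}
Let $j\in\{1,2\}$ and let $x,y\in\OO_j[\frac12]$ be non-zero and coprime. Then $(x/y)_{M,4}$ equals $(x/y)_{K_1}$ if $j=1$, and equals $1$ if $j=2$.
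\end{lemma}
\begin{proof}
It suffices to replace $y$ by an odd prime $\mathfrak l\nmid x$ of $K_j$. If $\mathfrak l\OO=\mathfrak L\sigma_j(\mathfrak L)$ splits, the symbol is $z\sigma_j(z)$ with $z=(x/\mathfrak L)_{M,4}$. This is $z^2=(x/\mathfrak l)_{K_1}$ for $j=1$, and $|z|^2=1$ for $j=2$. If $\mathfrak l$ is inert, the symbol is $(x/\mathfrak l)_{K_j}^{(\Nm\mathfrak l+1)/2}$ by Euler's criterion. Here $\Nm\mathfrak l\equiv1\bmod4$ for $j=1$, and $\Nm\mathfrak l\equiv3\bmod4$ for $j=2$.
\end{proof}

\subsection{Primes in a Frobenius class}\label{sFrob}
Fix $d,L_0,p_0$ as in Theorem~\ref{main} and $j,k,w_0,n$ as in Proposition~\ref{crit}. Note that $l=3$ and that $K_k$ is imaginary. All implied constants may depend on these data. We abbreviate $B_k$ to $B$.

Choose a positive multiple $N$ of $2^n$, coprime to $p_0$ and divisible by all primes ramified in $L_0$, such that $\mathrm{ord}_t(N)>\mathrm{ord}_t(B(w_0))$ for every $t\mid N$. Let $L$ be the compositum of $L_0$ and the ray class field of $M$ modulo $N$. Then $L/M$ is Galois and unramified outside $N$. Let $C\subset\Gal(L/M)$ be the Frobenius class of $w_0\OO$, and put $\delta_C=|C|/[L:M]$. Let $\PP$ be the set of primes $\pp\nmid N$ of $M$ that have degree one and Frobenius class $C$. If $\pp\in\PP$, then the prime $\Nm\pp$ has the same Frobenius class in $L_0$ as $p_0$.

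Every $\pp\in\PP$ has a generator $w\equiv w_0\bmod N$, which is unique up to a unit $\eta\equiv1\bmod N$. For such a unit, $\eta/\sigma_3(\eta)$ is a root of unity congruent to $1$ modulo $4$, so $\eta\in\OO_3$. Its norm to $K_k$ is $\pm1$ and is congruent to $1$ modulo $4$. Hence
\begin{equation}\label{units}
\Nm_{M/K_k}(\eta)=1\qquad\text{and}\qquad\chi_q(\eta)=1\quad\text{for all odd }q.
\end{equation}
It follows that $\pi_\pp=\Nm_{M/K_k}(w)$ depends only on $\pp$. By the choice of $N$, we can write $|B(w)|=b_0b_\pp$, where $b_\pp$ is coprime to $N$ and $b_0$ is a fixed divisor of $N$. For $q$ coprime to $N$, we define $\chi_q(\pp)=\chi_q(w)$ if $q\mid b_\pp$, and $\chi_q(\pp)=0$ otherwise. This too depends only on $\pp$. For odd $t\mid b_0$ we have $\chi_t(w)=\chi_t(w_0)$. So Proposition~\ref{crit} gives a fixed sign $\mu'$ with
\begin{equation}\label{esign}
e_d(\Nm\pp)=\mu's_\pp,\qquad s_\pp:=\chi_{b_\pp}(\pp)\qquad(\pp\in\PP).
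\end{equation}

\begin{lemma}\label{chars}
\emph{(a)} Let $q$ be coprime to $N$. There are ray class characters $\psi_1,\dots,\psi_{I_q}$ of $M$ modulo $Nq$ and constants $c_a$ of absolute value $1$ such that
\[
\chi_q(\pp)=\frac1{I_q}\sum_{a=1}^{I_q}c_a\psi_a(\pp)\qquad(\pp\in\PP,\ \pp\nmid q).
\]
If $q$ is a square, then $\psi_1=1$ and $c_1=1$. Apart from this case, each $\psi_a$ is ramified at some prime dividing $q$.

\emph{(b)} There are a unitary Hecke character $\lambda$ of $M$ modulo $N$ and a constant $c$ of absolute value $1$ such that $\pi_\pp/|\pi_\pp|=c\lambda(\pp)$ for all $\pp\in\PP$.
\end{lemma}
\begin{proof}
Extend $\chi_q$ by zero from $H_q$ to $G_q$. The result is the average of the $I_q$ characters $\xi$ of $G_q$ that restrict to $\chi_q$. By \eqref{units}, each $\xi$ is trivial on the units congruent to $1$ modulo $N$. Hence $(\gamma)\mapsto\xi(\gamma)$, for $\gamma\in M^\times$ coprime to $q$ with $\gamma\equiv1\bmod N$, is a character of a subgroup of the ray class group modulo $Nq$. Extend it to a character $\psi$ of the whole group, taking $\psi=1$ if $\xi=1$. The ratio $\xi(w)/\psi((w))$ is constant for $w\equiv w_0\bmod N$ coprime to $q$, which gives the formula. The case $\xi=1$ occurs exactly when $q$ is a square. If $\xi\ne1$, the conductor of $\psi$ divides $Nq$ but not $N$. This proves (a).

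For (b), the rule $(\gamma)\mapsto\Nm_{M/K_k}(\gamma)/|\Nm_{M/K_k}(\gamma)|$ for $\gamma\equiv1\bmod N$ is well defined by \eqref{units}. Let $\lambda$ be any extension of it to the group of fractional ideals coprime to $N$.
\end{proof}

For a smooth function $f$ supported in $[1,2]$, write $\|f\|=\max_{0\le a\le3}\sup|f^{(a)}|$. From now on $X$ is large.

\begin{lemma}\label{primes}
Assume ERH. Let $q\le X$ be coprime to $N$, and let $\psi$ be a ray class character modulo $Nq$ that is either trivial or ramified at a prime dividing $q$. For $m\in\Z$ and $f$ as above,
\[
\sum_{\pp\in\PP}\psi\lambda^m(\pp)f\!\left(\frac{\Nm\pp}X\right)\log\Nm\pp=\mathbf 1_{\psi=1,\,m=0}\cdot\delta_CX\int f+O(\|f\|\,\mathcal E).
\]
We may take $\mathcal E=X^{1/2}\log X$ if $m=0$. If $q,|m|\le(\log X)^6$, we may take $\mathcal E=X\exp(-c_0\sqrt{\log X})$ for some constant $c_0>0$.
\end{lemma}
\begin{proof}
We use Deuring's reduction to a cyclic extension, as in \cite{LO}. Pick $g\in C$ and let $E$ be the fixed field of $g$. The indicator function of $C$ equals $\delta_C\sum_\vartheta\bar\vartheta(g)\,\mathrm{Ind}\,\vartheta$, where $\vartheta$ runs over the characters of $\Gal(L/E)=\langle g\rangle$. Let $\Psi_\vartheta$ be the primitive Hecke character of $E$ that induces $\vartheta\cdot(\psi\lambda^m\circ\Nm_{E/M})$. Prime powers and primes of degree at least two contribute $O(\|f\|X^{1/2})$. Up to this error, our sum is
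\[
\delta_C\sum_\vartheta\bar\vartheta(g)\sum_{\mathfrak a\subset\OO_E}\Lambda(\mathfrak a)\Psi_\vartheta(\mathfrak a)f(\Nm\mathfrak a/X).
\]

If $m\neq0$, the archimedean component of $\Psi_\vartheta$ has infinite order on the maximal compact subgroup. If $m=0$ and $\psi\ne1$, then $\Psi_\vartheta$ is ramified above $q$, since $L/M$ is not. So $L(s,\Psi_\vartheta)$ is entire unless $m=0$, $\psi=1$ and $\vartheta=1$, in which case it is $\zeta_E(s)$.

The analytic conductor $\mathfrak c\ge3$ of $\Psi_\vartheta$ satisfies $\log\mathfrak c\ll\log(3q(|m|+1))$. By the explicit formula \cite[Chapter 5]{IK}, the sum over $\mathfrak a$ equals
\[
\mathbf 1_{\Psi_\vartheta=1}\cdot X\int f-\sum_\rho\tilde f(\rho)X^\rho+O(\|f\|\log\mathfrak c),
\]
where $\rho$ runs over the non-trivial zeros and $\tilde f$ is the Mellin transform. We have $\tilde f(\rho)\ll\|f\|(1+|\Im\rho|)^{-3}$, and there are $O(\log(\mathfrak c(|T|+3)))$ zeros with $|\Im\rho-T|\le1$.

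If $m=0$, then $\Psi_\vartheta$ has finite order. Each $\rho$ is then a zero of the Dedekind zeta function of the cyclic extension of $E$ cut out by $\Psi_\vartheta$. So $\Re\rho=\frac12$, and the first estimate follows.

If $m\ne0$, we use the unconditional zero-free region
\[
\Re s\ge1-\frac{c_1}{\log(\mathfrak c(|\Im s|+3))},
\]
where $c_1>0$ depends only on $E$; see \cite{Col} or \cite[Chapter 5]{IK}. There is no exceptional zero, because $\Psi_\vartheta^2$ is not a power of the norm character. Splitting the zeros at $|\Im\rho|=\exp(\sqrt{\log X})$ gives the second estimate.
\end{proof}

\subsection{The divisor switch}
Fix a non-zero smooth function $W$ supported in $[1,2]$ with $0\le W\le1$. Put
\[
R=(\log X)^3,\qquad Q=X^{1/2}/R.
\]
For $\pp\in\PP$, put $\omega_\pp=W(\Nm\pp/X)\log\Nm\pp$ and
\[
\alpha_\pp=\sum_{q\mid b_\pp}W\!\left(\frac qQ\right)\chi_q(\pp),\qquad
\beta_\pp=\sum_{r\mid b_\pp}W\!\left(\frac{b_\pp}{rQ}\right)\chi_r(\pp).
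\]
If $qr=b_\pp$, then $\chi_q(\pp)=s_\pp\chi_r(\pp)$ by \eqref{mult}. Therefore
\begin{equation}\label{switch}
\alpha_\pp=s_\pp\beta_\pp.
\end{equation}
If $\omega_\pp\neq0$, then $b_\pp\le\sqrt{2X}$. In that case only $r<2R$ contribute to $\beta_\pp$, and $|\beta_\pp|\le2R$. We will prove the following two estimates under ERH.

\begin{prop}\label{large}
We have $\displaystyle\sum_{\pp\in\PP}\omega_\pp\alpha_\pp\ll\frac X{(\log X)^2}$.
\end{prop}

\begin{prop}\label{small}
We have $\displaystyle\sum_{\pp\in\PP}\omega_\pp\beta_\pp\gg\frac X{(\log X)^{3/2}\log\log X}$.
\end{prop}

Together with \eqref{switch}, they show that for either sign $\epsilon$,
\[
2\sum_{\substack{\pp\in\PP\\ s_\pp=\epsilon}}\omega_\pp\beta_\pp=\sum_{\pp\in\PP}\omega_\pp\beta_\pp+\epsilon\sum_{\pp\in\PP}\omega_\pp\alpha_\pp\gg\frac X{(\log X)^{3/2}\log\log X}.
\]
Each term on the left is $O((\log X)^4)$. Hence there are $\gg X/(\log X)^6$ primes $\pp\in\PP$ with $\Nm\pp\le2X$ and $s_\pp=\epsilon$. At most four of them have the same norm, so Theorem~\ref{main} follows from \eqref{esign} on replacing $X$ by $X/2$. The rest of the paper proves Propositions~\ref{crit}, \ref{large} and~\ref{small}.

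\section{Proof of Proposition~\ref{crit}}\label{sAlg}
For a split prime $w$ of norm $p$, write $u=A_3(w)$ and $v=B_3(w)$. Then $p=u^2-2v^2$ with $u>\sqrt2|v|$, $v$ even and $\gcd(u,v)=1$. In particular $g:=u+v$ is positive, and $p=2g^2-(u+2v)^2$. We use the following criteria of Leonard and Williams \cite{LW}, in the forms recalled in \cite[Section 2]{KM1} and \cite[Section 4]{Koy}.

\begin{itemize}
\item We have $8\mid h(-8p)$ if and only if $u\equiv1,3\bmod8$. If $u\equiv1\bmod8$, then
\begin{equation}\label{LW8}
e_{-8}(p)=\leg uw_{M,4}.
\end{equation}
\item We have $8\mid h(-4p)$ if and only if $g\equiv1\bmod4$. In that case
\begin{equation}\label{LW4}
e_{-4}(p)=\leg gw_{M,4}\leg{2(u+2v)}g.
\end{equation}
\end{itemize}
The sign of $u+2v$ plays no role in \eqref{LW4}, since $g\equiv1\bmod4$.

Choose $w_0$ of norm $p_0$. Multiplying $w_0$ by $1+\sqrt2$ replaces $u$ by $3u+4v\equiv3u\bmod8$, so for $d=-8$ we may assume that $u\equiv1\bmod8$ at $w_0$. The relevant formula, \eqref{LW8} or \eqref{LW4}, then holds for all split primes $w\equiv w_0\bmod8$.

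For two functions on split primes with values in the roots of unity, we write $F\approx F'$ if, for some $n$, the ratio $F/F'$ is constant on the split primes $w\equiv w_0\bmod2^n$. Lemma~\ref{recip} allows us to invert a residue symbol up to $\approx$ whenever its two entries stay $2$-adically close to fixed non-zero values.

Let $j\in\{1,2\}$ and write $w$ as in \eqref{coords}. Since $D\ne0$, both $x$ and $y$ are non-zero. They are coprime in $\OO_j[\frac12]$, because the square of the norm of a common prime factor would divide $p$. We define
\[
\kappa_j(w)=\leg xy_{K_j}.
\]
This does not depend on the choice of $l\ne j$, which changes $y$ only by a unit of $\OO_j[\frac12]$. The main step is to show that $\kappa_j$ can be computed modulo either of the two integers $B_k(w)$ with $k\ne j$.

\begin{lemma}\label{transfer}
For $j\in\{1,2\}$ and any $k\ne j$, we have $[w]_{j,k}\approx\kappa_j(w)$.
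\end{lemma}
\begin{proof}
As $D\ne0$, we can fix $m_0\in\Z$ such that $x'+m_0y'\ne0$ at $w_0$. Let $n$ be large and let $w\equiv w_0\bmod2^n$ be a split prime. For each odd $t\mid D$, we have $x\equiv f'e$ and $y\equiv f''e\bmod t$ as in the proof of Lemma~\ref{rankone}, with $(f',f'')\ne(0,0)$. By the Chinese Remainder Theorem, there is an integer $m\equiv m_0\bmod2^n$ with $f'+mf''\not\equiv0\bmod t$ for all these $t$. Put
\[
z=x+my=z'+z''\varpi_j,\qquad z',z''\in\Z[\tfrac12].
\]
Then $z$ is coprime to $D$, and $\chi_t(w)=(z\bar z/t)$ for every odd $t\mid D$. Moreover $z$, $z'$, $y$ and $D$ are $2$-adically close to fixed non-zero values. Since $z\bar z>0$, Lemma~\ref{recip} and \eqref{normsym} give
\[
[w]_{j,k}=\leg{z\bar z}D\approx\leg D{z\bar z}=\leg Dz_{K_j}.
\]
By \eqref{det}, we have $2D\varpi_j=\bar zy-z\bar y\equiv\bar zy\bmod z$. Hence $\bar z$ and $y$ are coprime to $z$, and
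\[
\leg Dz_{K_j}=\leg{2\varpi_j}z_{K_j}\leg{\bar z}z_{K_j}\leg yz_{K_j}.
\]
The first factor is $\approx1$. The third is $\approx(z/y)_{K_j}=\kappa_j(w)$. For the second, note that $\bar z\equiv2z'\bmod z$, so $z'$ is coprime to $z\bar z=z'^2-\varpi_j^2z''^2$. Thus
\[
\leg{\bar z}z_{K_j}=\leg{2z'}{z\bar z}\approx\leg{z\bar z}{z'}=\leg{-\varpi_j^2}{z'}\approx1,
\]
because $-\varpi_j^2$ is $1$ or $2$.
\end{proof}

We now evaluate \eqref{LW8}. For $j=1,2$, write $w=x_j+y_j\sqrt2$ with $x_j,y_j\in\OO_j[\frac12]$. Then $\sigma_j(w)\equiv-2\sqrt2\,y_j\bmod w$, so $y_j$ is coprime to $w$. From $2u=w\sigma_3(w)+\sigma_1(w)\sigma_2(w)$ we get $u\equiv4y_1y_2\bmod w$. Lemmas~\ref{recip} and~\ref{lower} now give
\begin{equation}\label{quartic}
\leg uw_{M,4}\approx\leg w{y_1}_{M,4}\leg w{y_2}_{M,4}=\leg{x_1}{y_1}_{M,4}\leg{x_2}{y_2}_{M,4}=\kappa_1(w).
\end{equation}
By Lemma~\ref{transfer}, we have $\kappa_1(w)\approx[w]_{1,2}$. This proves the proposition for $d=-8$.

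Next we evaluate \eqref{LW4}. Since $w$ divides $u+v\sqrt2$, we have $g\equiv(1-1/\sqrt2)u\bmod w$, and $1-1/\sqrt2$ is a unit of $\OO[\frac12]$. So $(g/w)_{M,4}\approx\kappa_1(w)$ by \eqref{quartic}. As $g>0$, the other factor satisfies
\[
\leg{2(u+2v)}g=\leg{2v}g\approx\leg gv=\leg uv.
\]
For an odd prime $t\mid v$, Lemma~\ref{rankone} with $k=3$ gives $w\equiv ef\bmod t$ with $e\in\OO_1$ and $f\in\OO_2$. Then $u\equiv\Nm(e)\Nm(f)\bmod t$. Multiplying over $t$ and applying Lemma~\ref{transfer}, we obtain
\[
\leg uv=[w]_{1,3}\,[w]_{2,3}\approx\kappa_1(w)\kappa_2(w).
\]
The right-hand side of \eqref{LW4} is therefore $\approx\kappa_1(w)^2\kappa_2(w)=\kappa_2(w)$. One more application of Lemma~\ref{transfer} gives $\kappa_2(w)\approx[w]_{2,1}$, which proves the proposition for $d=-4$.

\section{Proof of Proposition~\ref{large}}
We return to the notation of Section~\ref{sFrob}. Interchanging the order of summation gives
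\[
\sum_{\pp\in\PP}\omega_\pp\alpha_\pp=\sum_{(q,N)=1}W\!\left(\frac qQ\right)\sum_{\pp\in\PP}\omega_\pp\chi_q(\pp).
\]
Only $Q\le q\le2Q$ contribute, and no $\pp$ with $\omega_\pp\ne0$ divides such a $q$. The weight $\omega_\pp$ depends only on $\Nm\pp$, so Lemma~\ref{chars}(a) and the case $m=0$ of Lemma~\ref{primes} apply. The coefficients in Lemma~\ref{chars}(a) have total absolute value $1$, and therefore
\[
\sum_{\pp\in\PP}\omega_\pp\chi_q(\pp)\ll X^{1/2}\log X+\mathbf 1_{q=\square}\cdot\frac X{I_q}.
\]
There are $O(Q^{1/2})$ squares in $[Q,2Q]$, and $I_q\gg Q/\log X$ by \eqref{index}. The whole sum is thus
\[
\ll QX^{1/2}\log X+XQ^{-1/2}\log X\ll\frac{X\log X}R=\frac X{(\log X)^2}.
\]

\section{Proof of Proposition~\ref{small}}
Write $\pi_\pp=\sqrt{\Nm\pp}\,e^{i\theta_\pp}$. Since $\varpi_k$ is purely imaginary, we have
\[
b_\pp=\frac{\sqrt{\Nm\pp}\,|\sin\theta_\pp|}{b_0|\varpi_k|}.
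\]
Put $R'=R/(b_0|\varpi_k|)$ and
\[
F_r(y,\theta)=W(y)\,W\!\left(\frac{R'}r\sqrt y\,|\sin\theta|\right).
\]
Then
\[
\sum_{\pp\in\PP}\omega_\pp\beta_\pp=\sum_{\substack{r<2R\\(r,N)=1}}T_r,\qquad
T_r=\sum_{\pp\in\PP}\chi_r(\pp)F_r\!\left(\frac{\Nm\pp}X,\theta_\pp\right)\log\Nm\pp.
\]

The function $F_r$ is smooth, because $W$ vanishes near $0$. Its partial derivatives of total order $a$ are $O_a(R^a)$. Hence it has a Fourier expansion
\[
F_r(y,\theta)=\sum_{m\in\Z}f_{r,m}(y)e^{im\theta},
\]
in which each $f_{r,m}$ is supported in $[1,2]$, $\|f_{r,m}\|\ll R^3$, and $\sup|f_{r,m}|\ll(R/|m|)^5$ for $m\ne0$.

Estimated trivially, the terms with $|m|>R^2$ contribute $O(XR^{-3})$ to $T_r$. For the remaining terms we have $r,|m|\le(\log X)^6$. We expand $\chi_r(\pp)$ and $e^{im\theta_\pp}$ by Lemma~\ref{chars} and apply the second estimate of Lemma~\ref{primes}. The errors add up to $O(R^5X\exp(-c_0\sqrt{\log X}))$, and a main term arises only when $m=0$ and $r$ is a square. Thus
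\[
T_r=\mathbf 1_{r=\square}\cdot\frac{\delta_CX}{I_r}J_r+O(XR^{-3}),\qquad
J_r=\frac1{2\pi}\int_0^{2\pi}\!\!\int_1^2F_r(y,\theta)\,dy\,d\theta.
\]

All the main terms are non-negative. Moreover, $J_r$ is a continuous function of $R'/r$. It is positive when $2\le R'/r\le4$, since $(R'/r)\sqrt y\,|\sin\theta|$ then takes every value in $[1,2]$ for each $y\in[1,2]$. So $J_r\gg1$ for $R'/4\le r\le R'/2$. This interval contains $\gg R^{1/2}$ squares coprime to $N$, and $I_r\ll R\log R$ for each of them by \eqref{index}. Summing over $r<2R$, we conclude that for some constant $c_2>0$,
\[
\sum_{\pp\in\PP}\omega_\pp\beta_\pp\ge\frac{c_2X}{R^{1/2}\log R}-O\!\left(\frac X{R^2}\right)\gg\frac X{(\log X)^{3/2}\log\log X}.
\]
This proves Proposition~\ref{small}, and with it Theorem~\ref{main}.

\end{document}
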